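# Faster Approximation Schemes for Multiperiod Knapsack

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gao, Birge and Gupta gave approximation schemes for the multiperiod binary knapsack problem and for its soft-capacity version. For both problems we give randomized schemes running in time $\tilde O(n/\varepsilon)$ and in time $\tilde O(n+T/\varepsilon^{1.961})$, where $T$ is the number of periods. For hard capacities we also obtain $\tilde O(n+1/\varepsilon^2)$, independent of $T$. The first two bounds are new even for ordinary 0-1 Knapsack.

## 1. Introduction

In the *multiperiod binary knapsack problem* (MPBKP) there are $n$ items and capacities $c_1\le\dots\le c_T$. Item $i$ has reward $r_i$, size $q_i$ and deadline $d_i\in\{1,\dots,T\}$. A set is feasible if, for every $t$, its items with $d_i\le t$ have total size at most $c_t$. The goal is to maximize the reward. The case $T=1$ is 0-1 Knapsack.

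In the *soft* version (MPBKP-S), extra capacity can be bought in period $t$ at unit price $B_t$ and remains available afterwards. The goal is to maximize the profit, which is reward minus cost.

All data are positive integers at most $U$. Every period has an item, so $T\le n$.

### Previous results

Gao, Birge and Gupta [9] approximate MPBKP in time
$$\tilde O\Big(\min\Big\{n+\frac{T^{3.25}}{\varepsilon^{2.25}},\ n+\frac{T^2}{\varepsilon^3},\ \frac{nT}{\varepsilon^2},\ \frac{n^2}{\varepsilon}\Big\}\Big).$$
For MPBKP-S they obtain the last two bounds. MPBKP is the same problem as job sequencing with deadlines, for which $O(n^2/\varepsilon)$ goes back to Sahni [14]. Jansen, Schumacher and Wambsganz [10] recently gave an exact algorithm with pseudopolynomial time $\tilde O(n+c_T^2)$.

For Knapsack, Chen, Lian, Mao and Zhang [6] and Mao [11] achieved $\tilde O(n+1/\varepsilon^2)$. Whether $\tilde O(n/\varepsilon)$ is possible is listed as open in [6], and I know of no later solution.

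Call $\alpha\in[1,2]$ a *convolution exponent* if the $(\min,+)$-convolution of length-$N$ arrays of $b$-bit integers can be computed, with failure probability $\eta$, in time $N^\alpha\,\mathrm{poly}(b,\log(N/\eta))$. The value $2$ is trivial. Following Alman and Vassilevska Williams [2] and work of Wang, Zhou [16, Lemma 3.6] obtained $\alpha<1.961$; we use this result as stated in [7].

Chen, Lian, Mao and Zhang [7] deduced the current record for Knapsack, $\tilde O(n+1/\varepsilon^{1+\alpha/2})$. The first algorithm of [9] calls a Knapsack scheme $T$ times with accuracy $\varepsilon/T$. Substituting this record therefore gives $\tilde O(n+T^{2.981}/\varepsilon^{1.981})$.

### New results

Each algorithm below returns a solution of value at least $(1-\varepsilon)\mathrm{OPT}$ with high probability.

**Theorem 1.** MPBKP and MPBKP-S can be approximated in time $\tilde O(n/\varepsilon)$.

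**Theorem 2.** For every convolution exponent $\alpha$, MPBKP and MPBKP-S can be approximated in time $\tilde O(n+T/\varepsilon^\alpha)$. In particular, time $\tilde O(n+T/\varepsilon^{1.961})$ suffices.

**Theorem 3.** MPBKP can be approximated in time $\tilde O(n+1/\varepsilon^2)$.

Theorem 2 improves the first two bounds of [9], and Theorem 1 improves the last two. For $T=1$, Theorem 1 answers the question in [6], and Theorem 2 lowers the exponent of [7] from $1+\alpha/2$ to $\alpha$.

Throughout, $L=\lceil\log_2(2nU/\varepsilon)\rceil$, and $\tilde O$ hides powers of $L$. "High probability" means $1-2^{-cL}$ for any desired constant $c$. Like the algorithm of [7], and unlike those of [9], ours are randomized and carry a factor polynomial in $\log U$. Solutions are recovered through back pointers.

Sections 2 and 3 give two ways to add items to a table of partial solutions without paying a rounding error for each item. Section 4 handles many periods without paying a fixed error for each period. Section 5 shows that only $\tilde O(1/\varepsilon)$ items need the full treatment of Section 2.

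## 2. Adding items to a table

A *point* is a pair $x=(r(x),v(x))$ of $O(L)$-bit integers, called its reward and value. Item $i$ is the point $(r_i,-q_i)$. Write $\Sigma(J)$ for the set of subset sums of an item set $J$. We say that $x$ **$\tau$-covers** $y$ if
$$|r(x)-r(y)|\le\tau\quad\text{and}\quad v(x)\ge v(y).$$

**Extension problem.** Given a set $P$ of points with nonnegative rewards, an item set $J$, and powers of two $\tau\le R$, find $\tilde O(R/\tau)$ points of $P+\Sigma(J)$ that $\tau$-cover every point of $P+\Sigma(J)$ with reward at most $R$.

There are only $2^{O(L)}$ possible points, so it suffices to cover each fixed target with high probability.

### 2.1 Local optima

Fix a power of two $\rho=\Theta(\tau/L^3)$, with a sufficiently small constant. Put $W_j=4R/2^j$ and define $h$ by $W_h=\rho/64$. For each power of two $\Delta\in[1/4,2^{O(L)}]$, put
$$\sigma=8\Delta/\rho,\qquad \nu=\Delta/(8h).$$
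A **shape** is a pair $(\lambda,W_j)$ with $1\le j\le h$ such that, for some $\Delta$, the slope $\lambda$ is a multiple of $\nu/W_j$ and $|\lambda|<\sigma$. Thus
$$\text{there are }\tilde O(W/\rho)\text{ shapes of width }W.\tag{1}$$

Let $\succeq_\lambda$ compare points lexicographically by $(v-\lambda r,\,-r)$. This total order is invariant under translation. A point $a\in A$ is **locally optimal** in $A$ for $(\lambda,W)$ if $a\succeq_\lambda a'$ for all $a'\in A$ with $|r(a')-r(a)|\le W$.

For a target $y$, define the **score**
$$\mathrm{sc}(x)=(v(x)-v(y)+1)\,2^{-|r(x)-r(y)|/(4\rho)}.$$
Values are $O(L)$-bit integers, so
$$\mathrm{sc}(x)\ge2^{-O(L)}\quad\text{implies that $x$ $O(\rho L)$-covers $y$.}\tag{2}$$

The next lemma says that one summand of a sum can be made locally optimal, while the other compensates for small displacements of it.

**Lemma 4.** Let $A,B$ be finite sets of points with nonnegative rewards. Suppose the maximum score $M$ on $A+B$ is positive and is attained at reward at most $2R$. After possibly exchanging $A$ and $B$, there are a shape $(\lambda,W)$ and a point $a\in A$ such that:

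1. $a$ is locally optimal in $A$ for $(\lambda,W)$.
2. For every point $a'\succeq_\lambda a$ with $|r(a')-r(a)|\le W$, whether or not it is in $A$, some $b\in B$ has $\mathrm{sc}(a'+b)\ge M/4$.

*Proof.* Let $a_0+b_0=(z,v_0)$ attain $M$, and put $D=v_0-v(y)+1\ge1$. Take the power of two $\Delta\in[D/4,D/2)$. Since $2^{1/4}<5/4$, maximality gives
$$v(x)\le v_0+\Delta\quad\text{for all }x\in A+B\text{ with }|r(x)-z|\le\rho.\tag{3}$$
Also, any point with $|r-z|\le\rho$ and $v\ge v_0-\Delta$ has score at least $M/4$.

*Step 1: an interval of good splits.* For real $t$, let
$$f(t)=\max\{v(a)-\sigma|r(a)-t|:\ a\in A,\ |r(a)-t|\le\rho/2\},$$
with $\max\emptyset=-\infty$. Define $g$ from $B$ in the same way. Call $t$ *good* if $f(t)+g(z-t)\ge v_0-\Delta$. The good set is a finite union of closed intervals, and it contains $r(a_0)$.

At a good $t$, inequality (3) shows that the penalties of any two maximizers sum to at most $2\Delta$. So these maximizers are within $\rho/4$ of $t$ and $z-t$, respectively. The cutoff $\rho/2$ is therefore irrelevant near $t$, and both functions are $\sigma$-Lipschitz there.

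Let $I=[l,u]$ be the component of the good set containing $r(a_0)$. Then $u-l\le z+\rho/2<W_0$. By continuity, $f(t)+g(z-t)=v_0-\Delta$ at both endpoints, while the sum is at least $v_0$ at $r(a_0)$. So one of the two summands exceeds its chord over $I$ by at least $\Delta/2$ somewhere. By symmetry, assume it is $f$.

*Step 2: rounding the slope.* Let $\lambda_0\in[-\sigma,\sigma]$ be the slope of that chord. For each slope $\lambda_j$ below, let $t_j$ be the leftmost maximizer of $f(t)-\lambda_jt$ on $I$. Assume that $t_0$ is in the left half of $I$. In the other case, use the same argument with decreasing slopes and with $u$ in place of $l$.

For $j=1,2,\dots$, let $\lambda_j$ be the least multiple of $\nu/W_j$ strictly above $\lambda_{j-1}$. Then $t_j\le t_{j-1}$. Stop at the first $j$ with $t_j-l\ge W_j$.

Put $H_j=f(t_j)-f(l)-\lambda_j(t_j-l)$, so that $H_0\ge\Delta/2$. Whenever step $j$ is performed we have $t_{j-1}-l<W_{j-1}$, and hence $H_j\ge H_{j-1}-2\nu$. For $j\le h$ it follows that
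$$\Delta/4\le H_j\le(\sigma-\lambda_j)(t_j-l)\le2\sigma(t_j-l).$$
This gives $\lambda_j<\sigma$ and $t_j-l\ge\rho/64=W_h$. So the process stops at some $j\le h$, and $(\lambda,W)=(\lambda_j,W_j)$ is a shape. Since $t_j$ is in the left half, $[t_j-W,t_j+W]\subseteq I$.

*Step 3: conclusion.* Let $a$ attain $f(t_j)$. Then $r(a)=t_j$, because otherwise moving $t$ towards $r(a)$ would increase $f(t)-\lambda t$ at rate at least $\sigma-|\lambda|>0$. Every $a'\in A$ satisfies $v(a')\le f(r(a'))$. With the choice of $t_j$ as leftmost maximizer, this proves (1) of the lemma.

For $a'$ as in (2) of the lemma, $t=r(a')$ is good and $v(a')\ge f(t)$. Let $b$ attain $g(z-t)$. Then $|r(a'+b)-z|\le\rho/2$ and $v(a'+b)\ge v_0-\Delta$, so the score is at least $M/4$. ∎

### 2.2 The algorithm

**Proposition 5.** The extension problem can be solved in time $\tilde O(|P|+(|J|+1)R/\tau)$.

*Proof.* To *prune* a set for $(\lambda,W)$, discard the points with reward above $2R$, and keep only the $\succeq_\lambda$-largest point in each reward interval $[kW,(k+1)W)$. To *thin* a set, prune it with $\lambda=0$ and $W=\rho$.

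A *sweep* prunes a starting set $X$. Then, for each item $x$ of a given list in turn, it replaces $X$ by $X\cup(X+x)$ and prunes again.

The procedure $\mathrm{Extend}(P,J)$ is as follows.

1. Thin $P$. If $|J|\le1$, return $P+\Sigma(J)$, thinned.
2. Split $J$ into halves $J_1,J_2$. For each $1\le k\le\log_2|P|+2$, draw $\Theta(L)$ samples of $P$, keeping each point independently with probability $2^{-k}$.
3. For $e=1,2$, let $P_e$ be the union of the results of sweeping through $J_e$, over all samples and all shapes.
4. Return $\mathrm{Extend}(P_1,J_2)\cup\mathrm{Extend}(P_2,J_1)$, thinned.

*Time.* For each sample and width, compute the upper convex hull within each reward interval. The first pruning for any slope then takes $\tilde O(R/W)$ time by binary search. The rest of a sweep takes $O(|J|R/W)$ operations. By the shape count (1), all sweeps of one call cost $\tilde O(|J|R/\rho)$. Summing over the recursion gives the stated bound.

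*Isolating a starting point.* Fix a target $y\in P+\Sigma(J)$, where $P$ is already thinned. We use sampling in the manner of Valiant and Vazirani [15]. Let $N_i$ be the set of $p\in P$ for which some point of $p+\Sigma(J)$ has score at least $4^{-i}$. Since $N_0\ne\emptyset$, some $i\le\log_2|P|$ satisfies $|N_{i+1}|\le2|N_i|$.

Choose $k$ with $2^{-k}|N_{i+1}|\in(1/4,1/2]$. With probability at least
$$|N_i|\,2^{-k}\,(1-2^{-k}|N_{i+1}|)\ge1/16,$$
a sample contains a point $p\in N_i$ and no other point of $N_{i+1}$. With high probability, one of our samples has this property. Fix that sample.

*The sweep succeeds.* Apply Lemma 4 to $\Sigma(J_1)$ and $\Sigma(J_2)$ with target $y-p$. By symmetry, suppose it gives $a\in\Sigma(J_1)$ and a shape $(\lambda,W)$. We claim that the corresponding sweep returns $p+a$.

Fix a subset with sum $a$, and let $a_t$ be the sum of its members among the first $t$ items. If the claim fails, some $p+a_t$ is pruned in favor of a point $p'+x\succ_\lambda p+a_t$ in the same interval. Here $p'$ is in the sample, and $x$ is a subset sum of the first $t$ items. Put
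$$a'=p'-p+x+(a-a_t).$$
Then $a'\succ_\lambda a$ and $|r(a')-r(a)|<W$.

If $p'=p$, then $a'\in\Sigma(J_1)$, which contradicts local optimality. If $p'\ne p$, Lemma 4 gives a point $p+a'+b\in p'+\Sigma(J)$ with score at least $4^{-i-1}$. Then $p'\in N_{i+1}$, which contradicts the choice of the sample. This proves the claim.

Now use Lemma 4 with $a'=a$. By (2), some point of $P_1+\Sigma(J_2)$ $O(\rho L)$-covers $y$, and it becomes the target of the recursive call. Each thinning adds at most $\rho$ to the error. The total error is $O(\rho L^2)\le\tau$. In particular, all points followed in this argument have reward at most $2R$. ∎

## 3. Adding items by convolution

**Proposition 6.** For every convolution exponent $\alpha$, the extension problem can be solved in time $\tilde O(|P|+|J|+(R/\tau)^\alpha)$.

A **skeleton** of a point set $Z$ is a subset that $\rho$-covers every point of $Z$ and contains every point that is locally optimal in $Z$ for some shape. All rewards in this section are nonnegative.

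**Lemma 7.** Let $Z'_j$ be a skeleton of $Z_j$ for $j=1,\dots,m$. For some $t=O(\rho L\log 2m)$, every point of $\sum_j Z_j$ with reward at most $2R-t$ is $t$-covered by a point of $\sum_jZ_j'$.

*Proof.* The case $m=1$ holds by definition. Otherwise, split the indices into halves and apply Lemma 4 to the two partial sums. By (2), the target is $O(\rho L)$-covered by some $a+b$ in which $a$ is locally optimal in its half.

Every summand of $a$ is locally optimal in its own set $Z_j$, since improving a summand would improve $a$. So these summands lie in the skeletons. Recurse on the other half with target $b$. ∎

**Lemma 8.** If all rewards in $X+Y$ are at most $\Gamma$, a skeleton of $X+Y$ with at most $|X|+|Y|+\tilde O(1+\Gamma/\rho)$ points can be found in time $\tilde O(|X|+|Y|+(\Gamma/\rho)^\alpha)$.

*Proof.* A local optimum for a width $W>\Gamma$ is a vertex of the upper hull of $X+Y$. There are at most $|X|+|Y|$ such vertices, and merging the two hulls finds them.

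For a shape with $W\le\Gamma$, index points by $\lfloor 2r/W\rfloor$. Find the $\succeq_\lambda$-largest point of each index in $X$ and in $Y$, using hulls as before. The order $\succeq_\lambda$ is represented by the additive integer key $m(v-\lambda r)-r$, for a suitable $O(L)$-bit integer $m$. So one convolution of length $O(\Gamma/W)$ finds the best pair for every index sum. The pair itself is recovered by storing an index in the low-order digits.

Pairs with equal index sum differ in reward by less than $W$. Hence every local optimum for this shape is found. One further convolution, with $\lambda=0$ and $W=\rho$, gives the covering property. The bounds follow from (1) and $\alpha\ge1$. ∎

*Proof of Proposition 6.* Discard points and items with reward above $R$, and fix a target together with a subset producing it. We use the two-level color coding of Bringmann [4], applied to Knapsack in [8].

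For each power of two $p$, let $n_p$ be the number of items with reward in $[p,2p)$. The target uses at most $k_p=\min\{n_p,\lceil R/p\rceil\}$ of them. Distribute these $n_p$ items at random among $k_p$ bins. With high probability, each bin receives at most $m=\Theta(L)$ target items.

Split each bin at random into $m^2$ groups, in $m$ independent trials. Each trial separates the target items of the bin with probability at least $1/2$. So with high probability the target belongs to
$$P+\sum_{\text{bins}}\ \bigcup_{\text{trials}}\ \sum_{\text{groups}}(\text{group}\cup\{0\})\ \subseteq\ P+\Sigma(J).$$

Write this expression as a binary formula of depth $O(L)$ with $\tilde O(|J|+1)$ gates. The maximum rewards of its leaves sum to at most $R+\sum_p 2p\,k_pm^3=\tilde O(R)$. The same bound therefore holds for the gates at any one depth.

Evaluate the formula from the deepest level upwards. Compute unions exactly, and replace each sum by a skeleton. By Lemma 8, the lists at each depth have total size $\tilde O(|P|+|J|+R/\rho)$, and the total time is as claimed.

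At each depth, the current target is a sum of points from some gates of that depth and from shallower leaves. Replacing the former by other points of the same gates gives another point of the formula. By Lemma 7, each depth therefore adds error $O(\rho L^2)$. After a final thinning, the total error is $O(\rho L^3)\le\tau$. ∎

## 4. Many periods: proofs of Theorems 1 and 2

MPBKP is the case $B_t=1+\sum_i r_i$ of MPBKP-S, so we treat MPBKP-S.

**States.** Put $\beta_t=\min_{t'\le t}B_{t'}$. Capacity first needed in period $t$ costs $\beta_t$ per unit. Since $\beta_t$ is nonincreasing, it is optimal to buy only the current shortfall.

A partial solution thus has a *state* $(\pi,s)$, consisting of its profit and the amount of the given capacity it has used. In period $t$ we add the rewards and sizes of the accepted items and then apply
$$\phi_t(\pi,s)=\big(\pi-\beta_t\max\{s-c_t,0\},\ \min\{s,c_t\}\big).$$
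Larger $\pi$ and smaller $s$ are never worse. We identify a state with the point $(\pi,-s)$.

Items with $r_i\ge\beta_{d_i}q_i$ can always be accepted without loss. Merge those of each period into one item. Give that item its own period just before the original one, with the same capacity and price, and delete empty periods. This at most doubles $T$.

Fix an optimal solution, with states $(\pi_t^*,s_t^*)$. If it accepts a nonempty set $A$ in period $t$, and $i\in A$, then
$$A\setminus\{i\}\text{ fits without a purchase},\qquad r(A\setminus\{i\})\le\pi_t^*-\pi_{t-1}^*.\tag{4}$$
If either statement failed, dropping $i$ would increase the profit. In particular, both $\pi_t^*$ and $s_t^*$ are nondecreasing.

**Algorithm.** Build a balanced binary tree whose nodes are intervals $(a,b]$ of periods. Let $\delta=\Theta(\varepsilon/L)$ be a sufficiently small power of two. We compute lists of attainable states $\mathcal L_0=\{(0,0)\},\mathcal L_1,\dots,\mathcal L_T$ in order. Let $F_t$ be the largest profit in $\mathcal L_t$.

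For every node $(a,b]$, copy a most profitable state of $\mathcal L_a$ into $\mathcal L_b$. Then do the following for each power of two $1\le R\le4\sum_i r_i$.

1. Take the states of $\mathcal L_a$ with $\pi\ge F_a-R$. Extend them by the items of $(a,b]$ to get a set $Q$ that $\delta R$-covers all sums of profit at most $F_a+2R$. After translation, this is an extension problem with range $4R$.
2. If the node is internal, put the points of $Q$ with $s\le c_{a+1}$ into $\mathcal L_b$. They need no purchase.
3. If the node is a leaf, put $\phi_b(Q)$ into $\mathcal L_b$. Also put in the most profitable state obtained by adding one item of period $b$ with $r_i>R$ to a point of $Q$ and applying $\phi_b$.

Step 1 uses only items with $r_i\le R$, so no item is used twice. For step 3, sort $Q$ by $s$ and store prefix maxima of $\pi$ and suffix maxima of $\pi-\beta_bs$. Each item then needs one binary search. The output is a solution of profit $F_T$.

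Every list has size $\tilde O(1/\varepsilon)$. There are $O(T)$ nodes, and each item belongs to $O(L)$ of them. Proposition 5 gives total time $\tilde O(n/\varepsilon)$, and Proposition 6 gives $\tilde O(n+T/\varepsilon^\alpha)$.

**Error.** Call an internal node $(a,b]$ *tight* if $s_b^*\ge c_{a+1}$. Ancestors of tight nodes are tight. The maximal nodes that are not tight partition the periods; call them *segments*. For a segment with parent $(a',b']$, put
$$\mu=(F_{b'}-F_{a'})+(\pi^*_{b'}-\pi^*_{a'}).$$
If the segment is the root, take $(a',b']$ to be the root itself. Since $F$ and $\pi^*$ are nondecreasing and lie in $[0,\mathrm{OPT}]$, the values $\mu$ sum to $O(L)\,\mathrm{OPT}$.

Call a segment boundary $t$ *reached* if $\mathcal L_t$ has a state with $s\le s_t^*$ and $\pi\ge\pi_t^*-2\delta\sum\mu$, where the sum is over the segments ending by $t$. Boundary $0$ is reached. Suppose that $a<T$ is reached by $(\pi,s)$, and let $(a,b]$ be the next segment. We show that a later boundary is reached.

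*Case 1: the segment is not the root, and $\pi+\pi^*_{b'}-\pi_a^*\le F_{a'}$.* The state copied from $\mathcal L_{a'}$ into $\mathcal L_{b'}$ has size at most $c_{a'+1}\le s^*_{b'}$. Its deficit $\pi^*_{b'}-F_{a'}$ is at most $\pi_a^*-\pi$. So $b'$ is reached.

*Case 2: otherwise.* Now $F_a-\pi\le\mu$ and $\pi_b^*-\pi_a^*\le\mu$. Take the least power of two $R\ge\max\{\mu,1\}$. Step 1 includes $(\pi,s)$. Its loss is an integer at most $\delta R$, and hence at most $2\delta\mu$. Let $A$ be the set that the optimum accepts in the segment.

- If the segment is internal, the optimum buys nothing in it. So $r(A)\le R$ and $s+q(A)\le s_b^*<c_{a+1}$, and step 2 keeps the covering point.
- If it is a leaf and all items of $A$ have reward at most $R$, then $r(A)\le2R$ by (4). The first part of step 3 applies.
- If it is a leaf and some $i\in A$ has $r_i>R$, then $r(A\setminus\{i\})\le R$ by (4). The optimum makes a purchase, so $s_b^*=c_b$. The second part of step 3 gives a state with enough profit and with size at most $c_b$.

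In each case $b$ is reached. Hence $T$ is reached, and $F_T\ge(1-O(\delta L))\mathrm{OPT}\ge(1-\varepsilon)\mathrm{OPT}$. ∎

## 5. Removing the dependence on $T$: proof of Theorem 3

We use scheduling language. Put $C_i=c_{d_i}$, discard items with $q_i>C_i$, and sort so that $0=C_0\le C_1\le\dots\le C_n$. Assume $n\ge2$.

In a sequence of distinct items, an item *ends* at the total size up to and including it. The sequence is a *schedule* if every item $i$ ends by $C_i$. A set is feasible exactly when it has a schedule, and then its index order is one. Let $G(a)$ be the optimum for the items $1,\dots,a$.

For a power of two $p$, *class $p$* consists of the items with reward in $[p,2p)$. For an index interval $J=(a,b]$, put $C_J=C_a$. Let $k_p(J)$ be the largest number of class-$p$ items of $J$ that can be scheduled starting at time $C_J$. The Moore–Hodgson algorithm [12] computes it in $\tilde O(|J|)$ time.

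Passing to a subinterval cannot increase $k_p$. Such schedules for disjoint intervals can be concatenated, so
$$\sum_J p\,k_p(J)\le\mathrm{OPT}\quad\text{for every family of disjoint intervals.}\tag{5}$$
The number $V=\max_p p\,k_p((0,n])$ satisfies $V\le\mathrm{OPT}\le O(L)V$.

Put $E=cwL^4$, where $c$ is a large constant and $w$ is the largest power of two for which $3E\le\varepsilon V$. Then $\mathrm{OPT}/w=\tilde O(1/\varepsilon)$. An item is *big* if its reward is at least $w$, and *tiny* otherwise. Put $\gamma=1/L^2$.

### 5.1 Replacing items by representatives

A **mixture** is a convex combination of two item sets, with the corresponding average size and reward. Its *width* is the absolute difference of the two rewards.

**Lemma 9.** Given a sequence of mixtures of width at most $\ell$, we can choose one of the two sets in each, in near-linear time, so that no prefix grows in size and every prefix loses at most $O(\ell L)$ reward.

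*Proof.* We use floating-variable rounding as in [3]. If one set is at least as good in both size and reward, choose it. Each remaining mixture is a base set plus a fraction $\theta$ of an increment, which has positive size and reward in $(0,\ell]$. To keep the numbers short, first round each $\theta$ down to a multiple of one over the number of mixtures. This loses at most $\ell$.

Treat separately the increments with size in $[2^j,2^{j+1})$, for each of the $O(L)$ values of $j$. Scan them in order. Whenever three scanned variables are fractional, change these three, preserving their total size and reward, until one becomes integral. At the end, round the remaining fractions down.

Just after a prefix has been scanned, its totals are unchanged, and at most two of its variables can change later. So it gains at most $4\cdot2^j$ in size and loses at most $2\ell$ in reward.

Finally, set the first four variables equal to $1$ to $0$, or all of them if there are fewer. Every prefix now either has no increment or has shed size at least $4\cdot2^j$. The loss is at most $6\ell$ for each $j$. ∎

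Let $Z$ be a set of items of one class $p\ge w$. A subset $Y\subseteq Z$ is a **layer** of $Z$ if the following holds. For every $x\in Z\setminus Y$ there are $g\ge0$, a power of two $\ell\in[w,8p]$, and two mixtures of size at most $q_x$:

- **(a)** a mixture of two single items of $Y$, with width at most $w$ and reward at least $r_x-\gamma wg/\ell$;
- **(b)** a mixture of two subsets of $Y$, with width at most $\ell$ and reward at least $r_x+g$.

Thus an item is represented poorly only if there is a much better alternative to it.

**Lemma 10.** After $\tilde O(|Z|+p/w)$ preprocessing, we can repeatedly remove a layer of the remaining set. Each layer has size $\tilde O(p/w)$ and takes time $\tilde O(p/w)$.

*Proof.* Let $D$ consist of the four items with largest $r_i/q_i$, or all items if there are fewer. Put $D$ into $Y$. Plot the other items with size horizontal and reward vertical.

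For each dyadic interval $I\subseteq[p,2p)$ of length at least $w$, let its *chain* be the increasing part of the upper convex hull of the items with reward in $I$. Call the intervals of length $w$ *cells*.

If $I$ has length $\ell>w$, its chain is a prefix of the chain of its lower half followed by a suffix of the chain of its upper half. The omitted vertices form at most two *retired chains*. If there are any, let $b$ be the first vertex of the chain of $I$ in the upper half, and let $a$ be its predecessor. If $b$ has no predecessor, put $a=b$ and take the line $ab$ to be horizontal. We also regard the chain of $[p,2p)$ as retired, with $\ell=8p$, $a=\emptyset$ and $b=D$.

Let $g_1(x)$ be the vertical distance of $x$ below the line $ab$, and let $g_2(x)=r(b)-r(x)$. Suppose $x$ lies on or vertically below a retired chain. Then both quantities are nonnegative, and the size of $x$ is at least that of $a$. So a mixture of $a$ and $b$ satisfies (b) with $g=\min\{g_1(x),g_2(x)\}$.

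Along a retired chain, $g_1$ is convex and $g_2$ is monotone. Their nonzero values lie between $2^{-O(L)}$ and $2^{O(L)}$. We can therefore partition its vertices into $\tilde O(\ell/w)$ consecutive *runs*, each inside one cell, such that on each run
$$\max g_j\le(1+\gamma w/\ell)\min g_j\qquad(j=1,2).$$
Put the end vertices of all runs, and all the items $a,b$, into $Y$. Summing over the dyadic intervals gives $|Y|=\tilde O(p/w)$.

Every vertex of a cell's chain is retired exactly once, so that chain is partitioned into runs. Consider $x\notin Y$ and the chain of its cell. If the size of $x$ is at least that of the last vertex, or if $x$ lies on or below an edge joining two runs, then (a) and (b) hold with $g=0$.

Otherwise, $x$ lies on or below a run. Let $\bar x$ be the mixture of the run's end vertices with size $q_x$. For $j=1,2$ we have $g_j(\bar x)\le(1+\gamma w/\ell)g_j(x)$, so
$$r_x-r(\bar x)=g_j(\bar x)-g_j(x)\le\gamma w\,g_j(x)/\ell.$$
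This proves (a).

Store each hull in the structure of Overmars and van Leeuwen [13], which supports updates and binary searches in polylogarithmic time. Each run is found by a constant number of searches, and each item lies in $O(L)$ hulls. ∎

**Lemma 11.** Let $S$ be a schedule with $r(S)\ge\mathrm{OPT}-D$. For some of its items $x$, let $Y_x$ be a layer of a set containing $x$. Suppose the $Y_x$ are disjoint from one another and from $S$, and $x$ ends by $C_i$ for every $i\in Y_x$.

Then each such $x$ can be replaced, in its position, by an item of $Y_x$, so that no position ends later and every prefix loses at most $2\gamma D+O(wL^2)$ reward.

*Proof.* Fix $\ell$. Replace the items $x$ having this value of $\ell$ by their mixtures (b), and apply Lemma 9. The result is a schedule, so its reward is at most $\mathrm{OPT}$. Hence the values $g$ of these items sum to at most $D+O(\ell L)$.

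Summing over $\ell$, the total loss in the mixtures (a) is at most
$$\sum_\ell\frac{\gamma w}{\ell}\big(D+O(\ell L)\big)\le2\gamma D+O(wL^2).$$
Now use the mixtures (a) and apply Lemma 9. ∎

Start from an optimal schedule and apply Lemma 11 $O(L^2)$ times. Since $\gamma=1/L^2$, the loss bounds of all these applications sum to $O(wL^4)$.

### 5.2 A structured near-optimal schedule

Build a balanced binary tree on the item indices. For $p\ge w$, call a node *$p$-active* if it has a parent with $k_p\ge1$. Call it *$p$-terminal* if, in addition, its own $k_p$ is $0$.

**The kernel.** We build a set $K$ of items, processing nodes in order of depth. At each $p$-active node $J$, remove $k_p(\text{parent of }J)+1$ successive layers from the class-$p$ items of $J$ not yet in $K$, and put them into $K$. By (5) and Lemma 10, $|K|=\tilde O(1/\varepsilon)$.

The class-$p$ item at a $p$-active leaf always enters $K$. So every big item outside $K$ lies in a unique terminal node of its class.

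**Blocks.** Truncate the tree by splitting a non-singleton node only if it meets $K$ or has $\sum_p p\,k_p(J)\ge w$. This sum includes the tiny classes. By (5), the truncated tree has $\tilde O(1/\varepsilon)$ nodes. It contains all active nodes.

Call its leaves *blocks*. A block is either a single item of $K$, or is disjoint from $K$ and has $\sum_p p\,k_p<w$.

For each node $J$ of the truncated tree and each $p\ge w$, compute one layer $Y_p(J)$ of the class-$p$ items in $J\setminus K$. All of this takes time $\tilde O(n+1/\varepsilon^2)$.

**Lemma 12.** There is a schedule $S$ with $r(S)\ge\mathrm{OPT}-E$ that visits the blocks in order and has the following properties.

1. In each block $B$ disjoint from $K$, its tiny items come first and end by $C_B$. Its big items follow in strictly increasing order of the depths of their terminal nodes.
2. Each $p$-terminal node contains at most one class-$p$ item of $S\setminus K$.
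3. Each big item $i\in S\setminus K$, of class $p$, has a *witness*: a node $N=(a,b]$ containing $i$, inside its terminal node, such that the reward of $S$ through $i$ is at least $G(a)-E$. Moreover, either $N$ is a block, or $i\in Y_p(J)$ for a child $J$ of $N$.

*Proof.* Start with an optimal set $S$, and restore index order after each application of Lemma 11. We proceed in phases $d=1,2,\dots$. Let $K_d$ be the part of $K$ built through depth $d$. Some items will be *frozen*, meaning that they are never replaced again. In phase $d$, a big item of $S$ is *free* if it is neither frozen nor in $K_d$.

We maintain this invariant, which holds for $d=0$:

> After phase $d$, each depth-$d$ node $J$ has at most $k_p(J)+1$ free class-$p$ items, and none if $k_p(J)=0$.

Every replacement in phase $d$ will stay within its class and its depth-$d$ node, and outside $K_{d-1}$. Items will be frozen only at the depth of their terminal node.

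*Cleaning.* This operation replaces every free item that ends by $C_J$, where $J$ is its depth-$d$ node, by an item from one of the layers removed at $J$.

To justify it, note that $J$ is $p$-active for the item's class $p$, so it has no class-$p$ item frozen in an earlier phase. Thus $S$ has at most $k_p(\text{parent of }J)+1$ class-$p$ items in $J\setminus K_{d-1}$. This is the number of layers. Each free item can therefore be assigned its own layer disjoint from $S$, and Lemma 11 applies.

Begin the phase by cleaning. The items of $J$ that remain free previously ended after $C_J$, so all but the first started after $C_J$. Hence each class has at most $k_p(J)+1$ of them, and only the first can belong to a class with $k_p(J)=0$. If it does, call it the *straddler* of $J$. It remains to eliminate the straddlers.

A straddler cannot start at or after $C_J$, because $k_p(J)=0$. So immediately after any cleaning, no free item precedes it in $J$.

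Give each straddler a pointer $N$, initially its block. Repeat the following steps, simultaneously for all straddlers.

1. Freeze each straddler that ends after $C_N$, with witness $N$.
2. For every other straddler with $N\ne J$, replace it by an item of $Y_p(N)$, unless it already belongs to that set. Then move $N$ to its parent.
3. Clean.

Lemma 11 applies in step 2, because the straddler ends by $C_N$ and is the only class-$p$ item of $S$ in $J\setminus K$. An unfrozen straddler with $N=J$ is not delayed by step 2, so step 3 replaces it by an item of $K_d$. After $O(L)$ iterations no straddler remains, and the invariant holds.

After the last phase no item is free. We have used Lemma 11 $O(L^2)$ times, and property 2 holds by construction.

*The witness inequality.* When $i$ is frozen with witness $(a,b]$, it ends after $C_a$. We could replace the part of $S$ through $i$ by an optimal schedule for $1,\dots,a$. So that part has reward at least $G(a)-(\mathrm{OPT}-r(S))$.

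The items then present in $J$ up to $i$ are not free, so they are never replaced. The items before $J$ form a prefix and stay before $J$. By Lemma 11, their total reward later drops by only $O(wL^4)$.

*The order within a block.* Two items of one block cannot be frozen in the same phase. Suppose $i$ is frozen first, with terminal node $J$, and $i'$ is frozen later. At that later time $i'$ ends after $C_J$, since its witness lies inside $J$. As $i$ cannot start at or after $C_J$, it precedes $i'$.

*Tiny items.* Call a tiny item in block $B$ *late* if it ends after $C_B$. All but the first late item start after $C_B$. So the late items of $B$ have total reward at most $w+2\sum_p p\,k_p(B)<3w$.

Scan the blocks in order. Delete the late items of a block if their total size exceeds the total size deleted so far. Each deletion at least doubles that total, so the lost reward is $O(wL)$.

In every block, the remaining late items now have total size at most the size deleted from earlier blocks. Move the tiny items to the front of each block. All tiny items, and all items that previously ended by $C_B$, now end by $C_B$. Any other item is overtaken only by late items, so it does not end later. The reordering does not reduce the reward through any big item. Taking $c$ large completes the proof. ∎

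### 5.3 The dynamic program

A state $(\pi,s)$ now represents a sequence of items and mixtures of width at most $w$, with reward $\pi$ and size at most the integer $s$. We round sizes up after each addition.

The moves below ensure that any rounding that increases no prefix size gives a schedule. By Lemma 9, a state can then be converted to a solution with loss at most $E$. In particular,
$$\pi\le G(b)+E\quad\text{for every state using only the items }1,\dots,b.\tag{6}$$

Let $R$ range over the powers of two from $w$ to $O(L)V$. Choose a power of two $\delta$ with $1/\delta=\tilde O(1/\varepsilon)$, small enough for the analysis below and such that always $\delta R\le w$. All rewards will be multiples of $\min\{1,\delta w\}$, so Proposition 5 applies after scaling.

The **$R$-table** of a list is formed from the states whose reward is within $R$ of the list's maximum. It keeps a smallest state in each reward interval $[k\delta R,(k+1)\delta R)$.

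We use a standard fact [1, 5]: $(\min,+)$-convolution with a convex array takes linear time. Suppose the least size of an addition is a convex nondecreasing function of its reward. Sampling that function at spacing $\delta R$, we can add it to a table with loss $O(\delta R)$. The time is near-linear in the two reward ranges divided by $\delta R$. We call this a *convex addition*. It applies to fractional sets of tiny items, taken in order of $r_i/q_i$ with at most one fractional item. It also applies to mixtures of two items from a given set.

We compute a list $\mathcal L_t$ at each block boundary, starting with $\mathcal L_0=\{(0,0)\}$. Let $F_t$ be its largest reward. There are two kinds of moves.

**Bulk move for a node $J=(a,b]$.** For every $R$, start from the $R$-table of $\mathcal L_a$. Add the items of $K\cap J$ by Proposition 5, with range $2R$ and tolerance $\delta R$. Then add tiny items of $J$, up to reward $R$, by convex addition. Keep the results with $s\le C_J$. If $J$ is a single item of $K$, use the bound $C_b$ instead.

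**Single move for a block $B$ disjoint from $K$ and a class $p\ge w$.** For every $R\ge p$, take the $R$-table of the list as it stood before the move, and add the following states to the list. As in the exact algorithm of [10], each item is applied only to a narrow range of states.

- **(A)** Let $J\supseteq B$ be a node with parent $(a,b]$, and let $i\in Y_p(J)\cap B$. Add $i$ to each state with $s+q_i\le C_i$ and $\pi+r_i\ge F_a-3E$.

- **(B)** Write $B=(a,b]$. Group the table into reward cells $X$ of length $w$, and group the class-$p$ items of $B$ into reward cells $I$ of length $w$. Let $s_X$ be the least size in $X$. Consider the pairs $(X,I)$ whose upper endpoints sum to at least $F_a-3E$, and for which some $i\in I$ has $s_X+q_i\le C_i$. For each such pair and each threshold $\theta=s_X+2^j-1$ with $0\le j\le O(L)$, perform a convex addition. It combines the states of $X$ of size at most $\theta$ with mixtures of two items $i\in I$ that both satisfy $\theta+q_i\le C_i$.

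Process the blocks $B=(a,b]$ in order. Start $\mathcal L_b$ with a state of largest reward from $\mathcal L_a$ and the results of the bulk move for $B$. If $B$ is disjoint from $K$, apply one single move for each big class occurring in it, in order of terminal depth. Finally, add the results of the bulk moves for all other nodes ending at $b$.

No state uses an item twice, and the size tests guarantee feasibility after rounding. We output the rounding of a state of reward $F_n$.

**Running time.** The values $F_t$ are nondecreasing, and there are $\tilde O(\mathrm{OPT}/w)$ nodes. By (6),
$$\sum_{(a,b]}(F_b-F_a+E)=\tilde O(\mathrm{OPT}).\tag{7}$$

The bulk move for $J$ costs $\tilde O(|J|+(|K\cap J|+1)/\delta)$. These costs sum to $\tilde O(n+1/\varepsilon^2)$.

In (A), every result has reward in $[F_a-3E,F_b]$. Scan the table upwards from the lower bound, using suffix minima of the sizes to stop at the last feasible state. Each item costs $\tilde O((F_b-F_a+E)/(\delta p))$. Since $|Y_p(J)|=\tilde O(p/w)$, the cost for $J$ is $\tilde O((F_b-F_a+E)/(w\delta))$.

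In (B), each pair considered produces a state whose reward is within $O(w)$ of the sum of the upper endpoints. So for fixed $I$, the relevant cells $X$ lie in a range of length $O(F_b-F_a+E)$, and the same scan finds them. Each pair costs $\tilde O(w/(\delta R))$, and there are $p/w\le R/w$ cells $I$. The cost for the block is again $\tilde O((F_b-F_a+E)/(w\delta))$.

To evaluate the convex functions in (B), handle the thresholds for each $I$ in decreasing order, inserting items into a dynamic hull as they become eligible. This costs $\tilde O(n)$ overall. Each list is read only a polylogarithmic number of times to build tables. By (7), the total time is
$$\tilde O\big(n+\mathrm{OPT}/(w\delta)\big)=\tilde O(n+1/\varepsilon^2).$$

**Error.** Let $S$ be the schedule of Lemma 12, with reward $\pi_t^*$ and size $s_t^*$ through boundary $t$.

Call a node $(a,b]$ *critical* if $\pi_b^*\ge G(a)-E$. The root is critical, and so is every node containing a witness. A node with $s_b^*>C_a$ is also critical, because the part of $S$ through $b$ could be replaced by an optimal schedule for $1,\dots,a$. For a critical node, put
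$$\mu=G(b)-G(a)+\pi_b^*-\pi_a^*+3E.$$
As in (7), these values sum to $\tilde O(\mathrm{OPT})$.

Starting at the root, split each non-block node that has $s_b^*>C_a$ or contains a big item of $S\setminus K$. Call the resulting nodes *segments*. We charge each segment to a critical node containing it:

- If the segment is the root, charge it to itself.
- If its parent is critical, charge it to the parent.
- Otherwise, the parent contains a big item of $S\setminus K$ whose witness contains the parent. Charge it to that witness.

By Lemma 12(2), each node is the witness of $O(L)$ items. So each node is charged $O(L^2)$ times.

We follow $S$ with a state $(\pi,s)$ satisfying $s\le s^*$ and $\pi\ge\pi^*-E$, where $(\pi^*,s^*)$ describes the current prefix of $S$. Consider a segment charged to $(a,b]$, and take $R\in[\mu,2\mu)$. By (6), the current list has maximum reward at most $G(b)+E$, while
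$$\pi\ge\pi_a^*-E\ge G(a)-2E-(\pi_b^*-\pi_a^*).$$
So our state is within $R$ of the maximum, and we can pass to the $R$-table at a loss of $\delta R$. Also, $S$ gains at most $R$ in the segment.

The bulk move follows $S$, with loss $O(\delta R)$, through a non-block segment, through a single item of $K$, or through the tiny items of a block. Its size test holds by the definition of segments and Lemma 12(1).

The big items of $S\setminus K$ occur in the order of the single moves. Let $i$ be one of them, with witness $(a',b']$. By Lemma 12(3) and (6),
$$\pi+r_i\ge G(a')-2E\ge F_{a'}-3E.$$
If the witness is not a block, rule (A) adds $i$.

If the witness is a block, let $X$ be the cell of our state, and put $D=s^*-s+1$. If $s-s_X\ge D$, switch to a smallest state of $X$. This loses at most $w$ and at least doubles $D$. In either case we now have $s-s_X\le s^*-s$. The least threshold $\theta\ge s$ therefore satisfies
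$$\theta\le s_X+2(s-s_X)\le s^*.$$
So $i$ is eligible for this threshold, and rule (B) follows $S$ with loss $O(\delta R)$.

No step adds more size than $S$ does, even after rounding up, because the sizes in $S$ are integers. Hence $D$ never decreases. Since $1\le D\le U+1$, there are $O(L)$ switches.

Each segment uses $O(L)$ moves. The total loss is therefore $O(wL)+\tilde O(\delta\,\mathrm{OPT})$, which is at most $E$ for a suitable $\delta$. This maintains the invariant to the end and gives $F_n\ge\mathrm{OPT}-2E$. After rounding, the reward is at least $\mathrm{OPT}-3E\ge(1-\varepsilon)\mathrm{OPT}$. ∎
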